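# Uniqueness in law for the heat equation with noise $u^p\dot W$, $p<1/2$, and other rough noise coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for the stochastic heat equation on $\mathbb R$ with space-time white noise, Lipschitz drift, and a noise coefficient $\sigma$ of linear growth that is locally almost monotone. The class contains every nonnegative monotone function and every continuous strictly positive function of linear growth. No modulus of continuity is needed, and $\sigma$ may vanish or jump. In particular, nonnegative solutions with $\sigma(u)=u^p$ are unique in law for $0<p<1/2$, with or without immigration. This completes Mytnik's 1998 theorem for $p>1/2$ and answers a question of Burdzy, Mueller and Perkins.

## 1. Introduction

Let $\dot W$ be space-time white noise. We study

$$\partial_tu=\tfrac12\partial_x^2u+b(t,x,u)+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0,\qquad t\ge0,\ x\in\mathbb R.\tag{1}$$

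### Previous results

*Hölder coefficients.* Mytnik and Perkins [MP] proved pathwise uniqueness when $\sigma$ is Hölder of order greater than $3/4$. The order $3/4$ was reached in [A1]. For $\sigma(u)=|u|^p$ with $0<p<3/4$, signed solutions are not unique even in law [BMP, MMP].

*Nonnegative solutions.* Uniqueness in law is classical for $\sigma(u)=\sqrt u$, although pathwise uniqueness fails [A2]. Mytnik [My] proved uniqueness in law for $\sigma(u)=u^p$, $1/2<p<1$, by duality. Duality also covers $\sqrt{u(1-u)}$, even with measurable drift [KT]. Li, Xiong and Yang [LXY] recently treated $\sqrt{u\,a(x,u)}$, with $a$ bounded, continuous, strictly positive and locally Lipschitz in $x$.

The range $p<1/2$ has remained open. There Burdzy, Mueller and Perkins proved pathwise nonuniqueness in the presence of immigration, and wrote: "We do not know if uniqueness in law fails for $p<1/2$" [BMP, Remark 2].

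*Nondegenerate coefficients.* On the torus, Han proved uniqueness in law for $\sigma$ bounded away from zero and Hölder of order greater than $2/3$ [H1], and then of any positive order [H2].

### New results

Let $C_{\rm tem}$ be the space of continuous $f$ with $\sup_xe^{-c|x|}|f(x)|<\infty$ for every $c>0$, with the topology given by these norms. A *solution* of (1) is an adapted process with continuous $C_{\rm tem}$-valued paths that satisfies the mild form of (1), on some filtered probability space carrying a white noise. The mild form is equivalent to the form tested against $C_c^\infty$ functions [S].

The sign of $\sigma$ can be absorbed into $W$, so we take $\sigma:\mathbb R\to[0,\infty)$. Our first assumption is standard.

**(H)** The drift $b$ is Borel, and for some $A<\infty$,
$$\sigma(r)+|b(t,x,r)|\le A(1+|r|),\qquad |b(t,x,r)-b(t,x,r')|\le A|r-r'|.$$

For $\kappa>1$, call an interval *$\kappa$-rising* if $\sigma(r)\le\kappa\sigma(r')$ for all $r\le r'$ in it. Call it *$\kappa$-falling* if this inequality holds for all $r\ge r'$ in it. We say that $\sigma$ is *locally almost monotone* if:

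**(M)** For every $\kappa>1$, each point of $\mathbb R$ lies in an open interval that is $\kappa$-rising or $\kappa$-falling.

Condition (M) is local. It holds for monotone functions and is preserved under multiplication by continuous strictly positive functions. It forces the upper and lower limits of $\sigma$ from either side of a point to agree up to every factor $\kappa>1$. So $\sigma$ has one-sided limits everywhere, and its set $D$ of discontinuities is countable.

**Theorem 1.** *Assume (H) and (M), and let $u_0\in C_{\rm tem}$.*

*(a) Any two solutions of (1) have the same law.*

*(b) If $\sigma$ is lower semicontinuous, a solution exists. It is the limit in law of the solutions with the Lipschitz coefficients $\sigma_n(r)=\inf_{r'}\{\sigma(r')+n|r-r'|\}$.*

*(c) If $\sigma(r_0)=0$, $b(\cdot,\cdot,r_0)\ge0$ and $u_0\ge r_0$, then every solution satisfies $u\ge r_0$. The same holds with all three inequalities reversed.*

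In particular, existence and uniqueness in law hold in the following cases.

1. Nonnegative solutions of $\partial_tu=\frac12\partial_x^2u+\psi(x)+u^p\dot W$, for **every $0<p\le1$** and every bounded Borel $\psi\ge0$. Take $\sigma(r)=(r^+)^p$. This answers the question of [BMP]. The limiting case $\sigma=\mathbf 1_{(0,\infty)}$ is also covered.
2. Every **continuous strictly positive** $\sigma$ of linear growth. This is the analogue for (1) of the Stroock–Varadhan theorem.
3. Every nonnegative, lower semicontinuous, **monotone** $\sigma$ of linear growth, even with a dense set of jumps.
4. $[0,1]$-valued solutions with $\sigma(u)=(u(1-u))^p$, for every $p>0$ and every Lipschitz $b(u)$ with $b(0)\ge0\ge b(1)$.

Condition (M) cannot be dropped even at one point. The coefficient $|r|^p$ satisfies it everywhere except at $0$, and uniqueness in law fails for it when $p<3/4$.

We do not treat the torus, measurable drifts, or $x$-dependent $\sigma$. In those respects Theorem 1 does not contain [H2], [KT] or [LXY].

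### Method

Our argument shares two features with the scheme that Debussche and Odasso [DO], building on [DD], used for the three-dimensional stochastic Navier–Stokes equations. They work with the Kolmogorov equations of finite-dimensional approximations and show that a uniform bound on *first* derivatives, with a modulus of continuity in time, suffices to pass to the limit. To obtain their estimates they add a large potential that absorbs the nonlinearity, and remove it afterwards. This gives a Markov family but not uniqueness, because the limit is too rough for Itô's formula.

Here too, only first derivatives are bounded uniformly, and a large potential absorbs the nonlinear drift. Our potential enters additively. We reach uniqueness by applying Itô's formula *before* passing to the limit, and by using the sign of the second derivatives in place of their size.

That sign is due to Cox, Fleischmann and Greven [CFG] for interacting diffusions, and was used for Lipschitz stochastic heat equations in [JKM]. Lattice backward equations and a spatial rescaling also appear in the uniqueness proof of [LXY].

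The main new step is an *adapted shift* of the solution. When $\sigma$ jumps, or vanishes like $r^p$ with $p<1$, no Lipschitz function lies between $\sigma$ and $\kappa\sigma$ for $\kappa$ near $1$. We instead move two solutions slightly in opposite directions, following the local monotonicity of $\sigma$. A single smooth coefficient then separates their noises. The shift changes only the drift, so the first-derivative bound controls its cost.

## 2. Itô fields and lattice approximation

Fix $T>0$. Let $G_t(x,y)=G_t(x-y)$ be the kernel of $e^{t\partial_x^2/2}$. For $1/\delta\in\mathbb N$, put
$$I_i=[(i-\tfrac12)\delta,(i+\tfrac12)\delta),\qquad(\Delta_\delta z)_i=\delta^{-2}(z_{i+1}-2z_i+z_{i-1}).$$
For $x\in I_i$ and $y\in I_j$, define
$$G^\delta_t(x,y)=\delta^{-1}(e^{t\Delta_\delta/2})_{ij}=\frac1{2\pi}\int_{-\pi/\delta}^{\pi/\delta}\cos(\xi\delta(i-j))\,e^{-t(1-\cos\xi\delta)/\delta^2}d\xi .$$
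In this integral $(1-\cos\xi\delta)/\delta^2\ge2\xi^2/\pi^2$. Also $\sum_j(e^{t\Delta_\delta/2})_{ij}e^{c\delta(j-i)}=e^{t(\cosh c\delta-1)/\delta^2}$. Hence the symmetric probability kernels $k=G$ and $k=G^\delta$ satisfy, uniformly in $\delta$ and $0<t\le T$,
$$k_t(x,y)\le Ct^{-1/2},\qquad\int k_t(x,y)e^{c|y|}dy\le C_ce^{c|x|}.\tag2$$
The Fourier formula gives $G^\delta\to G$ pointwise. Together with (2), this yields
$$\lim_{\delta\to0}\int|G^\delta_t-G_t|(x,y)\,e^{c|y|}dy=0\qquad(t>0,\ c>0).\tag3$$

Write
$$\mathcal M_k[v_0,\beta,g](t,x)=\int k_t(x,y)v_0(y)dy+\int_0^t\!\!\int k_{t-s}(x,y)\big[\beta(s,y)\,dy\,ds+g(s,y)W(ds,dy)\big]$$
and $\|f\|_{q,c}=\sup_xe^{-c|x|}(\mathbb E|f(x)|^q)^{1/q}$. For $q\ge2$, the Burkholder and Minkowski inequalities and (2) give
$$\|\mathcal M_k[v_0,\beta,g](t)\|_{q,c}^2\le C\|v_0\|_{q,c}^2+C\int_0^t\frac{\|\beta(s)\|_{q,c}^2+\|g(s)\|_{q,c}^2}{\sqrt{t-s}}\,ds.\tag4$$
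Below, "Gronwall's lemma" includes its version for the kernel $(t-s)^{-1/2}$.

A random field is *tempered* if all its norms $\|\cdot\|_{q,c}$, for $q\ge2$ and $c>0$, are locally bounded in time. An *Itô field* is a triple $(v,\beta,g)$ of tempered predictable fields such that $v$ is continuous and $v=\mathcal M_G[v(0),\beta,g]$. The initial value may be random. We set
$$N(v)=\sup_{t\le T}\big(\|v(t)\|_{2,1/2}+\|\beta(t)\|_{2,1/2}+\|g(t)\|_{2,1/2}\big).$$

Every solution $u$ of (1) gives an Itô field $(u,b(t,x,u),\sigma(u))$. To see that $u$ is tempered, stop when $\sup_xe^{-c|x|}|u(t,x)|$ reaches $n$, apply (4), (H) and Gronwall's lemma, and let $n\to\infty$.

For an integer $L\ge2$, put $\ell=L/\delta$ and $\Lambda=\{i\in\mathbb Z:|i|<\ell\}$.

**Lemma 2.** *Let $(v,\beta,g)$ be an Itô field and $\tau$ a stopping time. Let $B(t,x,r)$ and $\Sigma(t,x,r)$ be predictable, and Lipschitz in $r$ with a deterministic constant. Suppose that*
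$$|B|+|\Sigma|\le A'(1+|r|+|v|+|\beta|+|g|),$$
*and that $B(t,x,v)=\beta$ and $\Sigma(t,x,v)=g$ whenever $t<\tau$ and $|x|\le L$.*

*Then there are continuous adapted processes $X_i$, $i\in\mathbb Z$, with $X_i(0)=\delta^{-1}\int_{I_i}v(0,y)dy$ and*
$$dX_i=\tfrac12(\Delta_\delta X)_i\,dt+\delta^{-1}\!\int_{I_i}\big[B(t,y,X_i)\,dy\,dt+\Sigma(t,y,X_i)W(dt,dy)\big],\qquad i\in\Lambda.\tag5$$
*The field $X=\sum_iX_i\mathbf 1_{I_i}$ satisfies*
$$\sup_{t\le T}\|X(t)\|_{2,1/2}\le C(T,A',N(v)),\tag6$$
$$\lim_{\delta\to0}\int_{-L}^L\mathbb E\big[\mathbf 1_{t<\tau}|X-v|^2(t,x)\big]dx=0\qquad(0<t\le T).\tag7$$

*Proof.* Let $(\hat B,\hat\Sigma)$ equal $(B,\Sigma)$ on $\bigcup_{i\in\Lambda}I_i$ and $(\beta,g)$ elsewhere. By (4), Picard iteration solves
$$X=\mathcal M_{G^\delta}[v(0),\hat B(X),\hat\Sigma(X)].$$
The solution is constant on each cell, and the stochastic Fubini theorem gives (5). The growth bound, (4) and Gronwall's lemma give (6).

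Let $R^\delta=\mathcal M_{G^\delta}[v(0),\beta,g]-v$. By (2), (3) and dominated convergence, $\mathbb E|R^\delta(t,x)|^2\to0$ boundedly on $(0,T]\times[-L,L]$. We have
$$X-v=R^\delta+\mathcal M_{G^\delta}[0,\hat B(X)-\beta,\hat\Sigma(X)-g].$$
Before $\tau$, both integrands are bounded in absolute value by $C|X-v|\mathbf 1_{[-L,L]}$. So the integral $m_\delta(t)$ in (7) satisfies
$$m_\delta(t)\le2\int_{-L}^L\mathbb E|R^\delta(t,x)|^2dx+C\int_0^t(t-s)^{-1/2}m_\delta(s)\,ds .$$
The functions $m_\delta$ are uniformly bounded. Fatou's lemma and Gronwall's lemma give $\limsup_{\delta\to0}m_\delta=0$. ∎

Let $Q$ be the matrix of $\frac12\Delta_\delta$ on $\Lambda$ with zero boundary values. It is symmetric and has nonnegative off-diagonal entries. On $\Lambda$ we have $\frac12\Delta_\delta X=QX+\Gamma$, where $\Gamma_{\pm(\ell-1)}=X_{\pm\ell}/(2\delta^2)$ and all other $\Gamma_i$ vanish.

We use the weight
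$$\rho(x)=(e^{-|x|}-e^{|x|-2L})^+,\qquad\rho_i=\rho(i\delta).$$
For $i\ne0$ in $\Lambda$ we have $(Q\rho)_i=\delta^{-2}(\cosh\delta-1)\rho_i$, while $(Q\rho)_0\le0$. Moreover $\rho_{\pm(\ell-1)}=2e^{-L}\sinh\delta$. Using (6), we get
$$(Q\rho)_i\le\rho_i,\qquad\delta\sum_{i\in\Lambda}\rho_i\,\mathbb E|\Gamma_i(t)|\le C(T,A',N(v))\,e^{-L/2}.\tag8$$

The next estimate is a form of the usual $L^1$ contraction. Its constant does not depend on the bound for $c_2$.

**Lemma 3.** *Let $(v,c_1v+f,c_2v)$ be an Itô field with $v(0)\le0$, where $c_1,c_2$ are bounded and predictable and $|c_1|\le K$. Then*
$$\int e^{-|x|}\,\mathbb E\,v^+(T,x)\,dx\le e^{(1+K)T}\int_0^T\!\!\int e^{-|x|}\,\mathbb Ef^+\,dx\,dt.$$

*Proof.* Apply Lemma 2 with $\tau=\infty$, $B=c_1r+f$ and $\Sigma=c_2r$. Use Itô's formula for $\frac12(X_i+\sqrt{X_i^2+\varepsilon^2})$. Since $d\langle X_i\rangle\le C\delta^{-1}X_i^2dt$, the second-order term is $O(\varepsilon/\delta)$. Letting $\varepsilon\to0$ gives
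$$\mathbb EX_i^+(t)\le\int_0^t\mathbb E\Big[(QX^+)_i+KX_i^++|\Gamma_i|+\delta^{-1}\!\int_{I_i}f^+dy\Big]ds.$$
Sum against $\delta\rho_i$, and use (8) and Gronwall's lemma. Then let $\delta\to0$ and $L\to\infty$. ∎

## 3. A Kolmogorov equation with a large potential

**In Sections 3 and 4 we assume that $b$ is the restriction of a function in $C_c^\infty(\mathbb R^3)$.**

Call a functional *admissible* if it has the form
$$F(v)=\Phi(\langle v,\phi_1\rangle,\dots,\langle v,\phi_m\rangle),$$
where $0\le\phi_k\in C_c(\mathbb R)$, the function $\Phi$ is smooth with bounded derivatives of every positive order, and $\partial_k\partial_l\Phi\ge0$ for all $k,l$.

Fix such an $F$, and choose $M_0>0$ with
$$\|\nabla\Phi\|_\infty\sum_k\phi_k(x)\le\tfrac12M_0e^{-|x|}.$$
Take $L$ so large that each $\phi_k$ is supported in $[-L+2,L-2]$. Then $F^\delta(z)=F(\sum_{i\in\Lambda}z_i\mathbf 1_{I_i})$ satisfies
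$$|\partial_iF^\delta|\le\delta M_0\rho_i,\qquad\partial_i\partial_jF^\delta\ge0.\tag9$$

Choose a smooth function $\theta$ with $\theta''\in C_c^\infty(\mathbb R)$ and $\theta''(r)\ge\sup_{t,x}|\partial_r^2b(t,x,r)|$. Set
$$\mu=1+\|\partial_rb\|_\infty+\|\theta'\|_\infty,\qquad M(t)=M_0e^{\mu(T-t)},$$
$$J(v)=F(v(T))+\int_0^T\!\!\int M(t)e^{-|x|}\theta(v(t,x))\,dx\,dt .\tag{10}$$

Let $0\le\tilde\sigma\in C_c^\infty(\mathbb R)$. Put $a=\tilde\sigma^2$ and $b_i(t,r)=\delta^{-1}\int_{I_i}b(t,y,r)dy$. On $\mathbb R^\Lambda$ define
$$\mathcal L=\sum_{i}\Big[\frac{a(z_i)}{2\delta}\partial_i^2+\big((Qz)_i+b_i(t,z_i)\big)\partial_i\Big],\qquad\Pi(t,z)=\delta M(t)\sum_i\rho_i\theta(z_i).$$
Let $Z$ be the diffusion with generator $\mathcal L$, and set
$$U(t,z)=\mathbb E_{t,z}\Big[F^\delta(Z_T)+\int_t^T\Pi(s,Z_s)ds\Big].$$

The coefficients of $Z$, and the functions $F^\delta$ and $\Pi$, are smooth with bounded $z$-derivatives of every positive order. By differentiability of stochastic flows [Ku], the same is true of $U$, and
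$$\partial_tU+\mathcal LU+\Pi=0,\qquad U(T,\cdot)=F^\delta.\tag{11}$$
Those derivative bounds depend on $\tilde\sigma$ and $\delta$. The following ones are uniform.

**Lemma 4.** *The derivatives $V_i=\partial_iU$ and $H_{ij}=\partial_i\partial_jU$ satisfy*
$$|V_i|\le\delta M(t)\rho_i,\qquad H_{ij}\ge0.$$

*Proof.* We use the following maximum principle. Suppose that finitely many bounded $C^{1,2}$ functions $Y_\alpha$ satisfy $Y_\alpha(T,\cdot)\ge0$ and
$$\partial_tY_\alpha+\mathcal L^\alpha Y_\alpha+\sum_\gamma c_{\alpha\gamma}Y_\gamma\le0.$$
Here $\mathcal L^\alpha-\mathcal L$ is a bounded vector field, and the $c_{\alpha\gamma}$ are bounded functions, nonnegative for $\alpha\ne\gamma$. Then all $Y_\alpha\ge0$.

To prove this, add $\varepsilon e^{K(T-t)}(1+|z|^2)$ to every component. For large $K$ the differential inequalities become strict. If the new functions are not all positive, there is a largest time at which one of them vanishes somewhere. At that point each of the three terms in its inequality is nonnegative, a contradiction. Now let $\varepsilon\to0$.

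Differentiate (11), writing primes for derivatives in the state variable:
$$\Big(\partial_t+\mathcal L+\frac{a'(z_i)}{2\delta}\partial_i\Big)V_i+(QV)_i+b_i'V_i=-\delta M\rho_i\theta'(z_i).$$
By (8), the left-hand side with $V_i$ replaced by $\delta M\rho_i\pm V_i$ is at most
$$\delta M\rho_i\big(-\mu+1+\|\partial_rb\|_\infty+\|\theta'\|_\infty\big)=0.$$
The maximum principle and (9) give the first claim.

Differentiate once more:
$$\begin{aligned}&\Big(\partial_t+\mathcal L+\frac{a'(z_i)\partial_i+a'(z_j)\partial_j}{2\delta}\Big)H_{ij}+(QH+HQ)_{ij}+\Big(b_i'+b_j'+\mathbf 1_{i=j}\frac{a''(z_i)}{2\delta}\Big)H_{ij}\\&\qquad=-\mathbf 1_{i=j}\big(b_i''V_i+\delta M\rho_i\theta''(z_i)\big).\end{aligned}$$
The right-hand side is nonpositive, by the first claim and the choice of $\theta$. Different components of $H$ are coupled only through off-diagonal entries of $Q$. The maximum principle and (9) give $H_{ij}\ge0$. ∎

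For an Itô field $(v,\beta,g)$, define its drift error by
$$\mathcal E(v)=\mathbb E\int_0^T\!\!\int e^{-|x|}\,|\beta-b(t,x,v)|\,dx\,dt.$$
Let $\mathcal W$ denote the Wasserstein-1 distance between the laws of two random elements of $L^1(e^{-|x|}dx)$.

**Proposition 5.** *Let $\tilde\sigma\in C_c^\infty$ satisfy $0\le\tilde\sigma(r)\le4A(1+|r|)$. Let $(v^k,\beta^k,g^k)$, $k=1,2$, be Itô fields, possibly on different probability spaces, with stopping times $\tau^k$. Suppose that, for $|x|\le L$,*
$$0\le g^1\le\tilde\sigma(v^1)\quad\text{when }t<\tau^1,\qquad g^2\ge\tilde\sigma(v^2)\quad\text{when }t<\tau^2.$$
*Then*
$$\mathbb EJ(v^1)\le\mathbb EJ(v^2)+C\Big[\mathcal W(v^1(0),v^2(0))+e^{-L/2}+\sum_{k=1}^2\Big(\mathcal E(v^k)+\mathbb P(\tau^k\le T)^{1/2}\Big)\Big].$$
*The constant $C$ depends only on $T,A,b,\theta,M_0$ and an upper bound for the $N(v^k)$. In particular, it does not depend on $\tilde\sigma$ or $L$.*

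*Proof.* Put $f^k=\beta^k-b(t,x,v^k)$. Apply Lemma 2 to $v^k$ with
$$B^k=b(t,x,r)+f^k,\qquad\Sigma^1=\min\{|g^1|,\tilde\sigma(r)\},\qquad\Sigma^2=\max\{g^2,\tilde\sigma(r)\}.$$
The growth constant $A'$ depends only on $A$ and $b$. Call the resulting lattice processes $X^k$, and write
$$J^\delta(X)=F^\delta(X(T))+\int_0^T\Pi(t,X(t))\,dt.$$

The martingales in (5) are orthogonal because the cells are disjoint. Omitting the index $k$, Itô's formula and (11) give
$$\begin{aligned}\mathbb EJ^\delta(X)-\mathbb EU(0,X(0))={}&\mathbb E\int_0^T\sum_{i\in\Lambda}\frac{H_{ii}}{2\delta^2}\int_{I_i}\big(\Sigma(t,y,X_i)^2-a(X_i)\big)dy\,dt\\&+\mathbb E\int_0^T\sum_{i\in\Lambda}V_i\Big(\Gamma_i+\delta^{-1}\!\int_{I_i}f\,dy\Big)dt.\end{aligned}$$
By Lemma 4, the first term on the right is nonpositive for $k=1$ and nonnegative for $k=2$.

Note that $\rho_i\le2e^{-|x|}$ on $I_i$. By Lemma 4 and (8), the second term has absolute value at most $C(e^{-L/2}+\mathcal E(v^k))$. The gradient bound also gives
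$$|\mathbb EU(0,X^1(0))-\mathbb EU(0,X^2(0))|\le2M(0)\,\mathcal W(v^1(0),v^2(0)).$$
This proves the claimed inequality with $J^\delta(X^k)$ in place of $J(v^k)$.

It remains to let $\delta\to0$. Use (7) on $\{t<\tau\}$, and use (6) with the Cauchy–Schwarz inequality on the complement. For $0<t\le T$ this gives
$$\limsup_{\delta\to0}\int_{-L}^Le^{-|x|}\,\mathbb E|X-v|(t,x)\,dx\le C\,\mathbb P(\tau\le T)^{1/2}.$$
The step functions $\sum_{i\in\Lambda}\rho_i\mathbf 1_{I_i}$ converge uniformly to $\rho$, and
$$\int(e^{-|x|}-\rho(x))e^{|x|/2}dx\le Ce^{-L/2}.$$
Since $\theta$ is Lipschitz and $F$ is $M_0$-Lipschitz on $L^1([-L,L],e^{-|x|}dx)$, it follows that
$$\limsup_{\delta\to0}\mathbb E|J^\delta(X)-J(v)|\le C\big(\mathbb P(\tau\le T)^{1/2}+e^{-L/2}\big).\qquad∎$$

## 4. The adapted shift and uniqueness for smooth drifts

**Lemma 6.** *Let $1<\kappa\le2$ and $R>0$. There are $\gamma>0$ and $\chi\in C_c^\infty(\mathbb R;[-1,1])$ with the following property. For every sufficiently small $\varepsilon>0$ there is $\tilde\sigma_\varepsilon\in C_c^\infty$, with $0\le\tilde\sigma_\varepsilon(r)\le4A(1+|r|)$, such that*
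$$\sigma(r)\le\tilde\sigma_\varepsilon\big(r+\varepsilon\chi(r')\big),\qquad\tilde\sigma_\varepsilon\big(r-\varepsilon\chi(r')\big)\le\kappa^2\sigma(r)\tag{12}$$
*whenever $|r|\le R$ and $|r-r'|\le\gamma$.*

The point is that $\gamma$ and $\chi$ do not depend on $\varepsilon$.

*Proof.* Let $O_+$ be the union of the open $\kappa$-rising intervals, and $O_-$ the union of the open $\kappa$-falling intervals. By (M), $O_+\cup O_-=\mathbb R$. Hence $K_\pm=[-R,R]\setminus O_\mp$ are disjoint compact sets with $K_\pm\subset O_\pm$.

Choose bounded open sets $E_\pm\supset K_\pm$ with disjoint closures $\overline E_\pm\subset O_\pm$. Then $K_0=[-R,R]\setminus(E_+\cup E_-)$ is a compact subset of $O_+\cap O_-$. Choose $\gamma$ and $\chi$ so that $\chi=\pm1$ within distance $\gamma$ of $\overline E_\pm$.

By Lebesgue's number lemma, for all small $\varepsilon\le1$ the interval $[r-2\varepsilon,r+2\varepsilon]$ is $\kappa$-rising for every $r\in\overline E_+\cup K_0$ and $\kappa$-falling for every $r\in\overline E_-\cup K_0$. Consequently, if $|r|\le R$, $|r-r'|\le\gamma$ and $|y|\le\varepsilon$, then
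$$\sigma(r)\le\kappa\,\sigma\big(r+\varepsilon\chi(r')+y\big),\qquad\sigma\big(r-\varepsilon\chi(r')+y\big)\le\kappa\,\sigma(r).\tag{13}$$
Indeed, for $r\in E_+$ the first shifted point lies in $[r,r+2\varepsilon]$ and the second in $[r-2\varepsilon,r]$. For $r\in E_-$ the positions are reversed. For $r\in K_0$ the interval is both rising and falling, so the positions do not matter.

Let $j_\varepsilon$ be a smooth probability density supported in $[-\varepsilon,\varepsilon]$. Let $\zeta\in C_c^\infty(\mathbb R;[0,1])$ equal $1$ on $[-R-1,R+1]$. Put
$$\tilde\sigma_\varepsilon(r)=\kappa\,\zeta(r)\int\sigma(r+y)j_\varepsilon(y)\,dy.$$
Averaging (13) over $y$ gives (12), and (H) gives the growth bound. ∎

**Proposition 7.** *Let $(u,b(t,x,u),\sigma(u))$ and $(u',b(t,x,u'),\sigma(u'))$ be Itô fields whose initial values have the same law. Then $u$ and $u'$ have the same law.*

*Proof.* **Step 1: rescale one solution.** Fix $\lambda\in(1,2]$, and put
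$$\kappa=\lambda^{1/4},\qquad u^1=u,\qquad u^2(t,x)=u'(\lambda^2t,\lambda x).$$
Under this change of variables the heat kernel gains a factor $\lambda^{-1}$ and the white-noise measure a factor $\lambda^{3/2}$. So $u^2$ is an Itô field for the rescaled filtration and noise. Its drift is $\lambda^2b(\lambda^2t,\lambda x,u^2)$ and its noise coefficient is $\kappa^2\sigma(u^2)$. Since $u'$ is tempered, $N(u^2)$ is bounded uniformly in $\lambda$.

**Step 2: shift both solutions.** Fix $L$ and $R$, and take $\gamma,\chi$ from Lemma 6. For $k=1,2$, let $\bar u^k$ be $u^k$ truncated to $[-R,R]$ and extended to $t<0$ by its value at time $0$.

Let $\bar u^k_n$ be the convolution of $\bar u^k$ with a smooth probability density supported in $(0,1/n)\times(-1/n,1/n)$. This convolution uses only the past. Thus
$$\eta^k=\chi(\bar u_n^k)$$
is adapted and smooth in $(t,x)$. Its first and second derivatives are bounded by a deterministic constant that does not depend on $\varepsilon$.

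Define
$$\tau^k=\inf\Big\{t\ge0:\ \max_{|x|\le L}|u^k(t,x)|\ge R\ \text{ or }\ \max_{|x|\le L}|u^k-\bar u^k_n|(t,x)\ge\gamma\Big\}.$$
By continuity, $\bar u^k_n\to\bar u^k$ locally uniformly. Hence
$$\limsup_{n\to\infty}\mathbb P(\tau^k\le T)\le\mathbb P\Big(\max_{[0,T]\times[-L,L]}|u^k|\ge R\Big).\tag{14}$$

Now set
$$v^1=u^1+\varepsilon\eta^1,\qquad v^2=u^2-\varepsilon\eta^2.$$
By Duhamel's formula for $\eta^k$, these are Itô fields. The drift of $v^k$ differs from that of $u^k$ by $\pm\varepsilon(\partial_t-\frac12\partial_x^2)\eta^k$, and the noise coefficient is unchanged. For $|x|\le L$ and before the respective stopping times, (12) gives
$$\sigma(u^1)\le\tilde\sigma_\varepsilon(v^1),\qquad\kappa^2\sigma(u^2)\ge\tilde\sigma_\varepsilon(v^2).$$
So Proposition 5 applies.

**Step 3: take limits.** With the other parameters fixed, $N(v^k)\le N(u^k)+1$ for all small $\varepsilon$. For such $\varepsilon$, the constant in Proposition 5 is independent of $\varepsilon,n,R,L$ and $\lambda$.

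Let $\varepsilon\to0$, then $n\to\infty$, then $R\to\infty$, and then $L\to\infty$. Using (14) and $\mathcal E(u^1)=0$, we obtain
$$\mathbb EJ(u)\le\mathbb EJ(u^2)+C\big[\mathcal W(u'(0),u^2(0))+\mathcal E(u^2)\big].$$

Now let $\lambda\downarrow1$. Then $\mathcal E(u^2)\to0$ because $b\in C_c^\infty$. By continuity of $u'$ and the uniform bound on $N(u^2)$, we have $u^2(t)\to u'(t)$ in $L^1(e^{-|x|}dx\,d\mathbb P)$, boundedly in $t\in[0,T]$. Therefore $\mathbb EJ(u)\le\mathbb EJ(u')$. Exchanging the two solutions gives
$$\mathbb EJ(u)=\mathbb EJ(u').$$

**Step 4: remove the potential.** The same identity holds for $F=0$ with the same $M_0$ and $\theta$. Subtracting the two identities cancels the integral in (10). So
$$\mathbb EF(u(T))=\mathbb EF(u'(T))\qquad\text{for every admissible }F.$$

Given $\Phi_0\in C_c^\infty(\mathbb R^m)$, take $\Phi_1(y)=\vartheta(y_1+\dots+y_m)$, where $0\le\vartheta''\in C_c^\infty$ is large on a sufficiently large interval. Both $\Phi_1$ and $\Phi_0+\Phi_1$ define admissible functionals. The identity therefore holds for $\Phi_0$ as well. Hence $u(T)$ and $u'(T)$ have the same law, for every $T$.

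**Step 5: pass to several times.** Suppose the joint laws at times $t_1<\dots<t_m$ agree. Reweight both probability measures by the same bounded, positive, mean-one function of the values at those times.

After $t_m$, each noise is still a white noise. So $u(t_m+\cdot)$ and $u'(t_m+\cdot)$ satisfy the hypotheses of the proposition with drift $b(t_m+\cdot,\cdot,\cdot)$. By Step 4, the reweighted laws of $u$ and $u'$ agree at any time $t_{m+1}>t_m$. Induction gives equality of all finite-dimensional distributions. ∎

## 5. Limits of approximate solutions

We return to drifts satisfying (H). The next lemma handles the jumps of $\sigma$.

**Lemma 8.** *For every Itô field $(v,\beta,g)$ and every $r\in\mathbb R$, we have $g\mathbf 1_{\{v=r\}}=0$ almost everywhere for $dt\,dx\,d\mathbb P$.*

*Proof.* For $0<h\le1$, put
$$Y_h(t,x)=h^{-1/2}\big(v(t,x+h)-v(t,x)\big),\qquad k_h(s,y)=h^{-1}\big(G_s(y+h)-G_s(y)\big)^2.$$
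Then
$$\int_0^\infty\!\!\int k_h\,dy\,ds=h^{-1}\int_0^\infty\big(G_s(0)-G_s(h)\big)ds=1.$$
The integral of $k_he^{c|y|}$ over $(0,T]\times\mathbb R$, outside any fixed neighbourhood of the origin, is $O(h)$. So $k_h$ is an approximate identity.

Restart the mild formula at a time $t_0\ge0$. We have
$$\int|G_s(y+h)-G_s(y)|e^{c|y|}dy\le Chs^{-1/2}.$$
Hence the initial value and the drift contribute $O(h^{1/2})$ to $Y_h$ in $L^4(\Omega)$, locally uniformly on $\{t>t_0\}$.

Fix a compact set $K\subset(0,\infty)\times\mathbb R$. Taking $t_0=0$ and using Burkholder's inequality shows that $Y_h^2$ is bounded in $L^2(K\times\Omega)$. For any $t_0$ and any bounded $\mathcal F_{t_0}$-measurable $\xi$, the Itô isometry gives
$$\mathbb E[\xi Y_h^2(t,x)]=\int_{t_0}^t\!\int k_h(t-s,x-y)\,\mathbb E[\xi g^2(s,y)]\,dy\,ds+o(1).$$
This converges to $\mathbb E[\xi g^2(t,x)]$ in $L^1_{\rm loc}(\{t>t_0\})$.

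Products of such $\xi$ with bounded deterministic functions compactly supported in $\{t>t_0\}$ span, as $t_0$ varies, a dense subspace of the predictable elements of $L^2(K\times\Omega)$. Therefore $Y_h^2\to g^2$ weakly in that space. Testing against $\mathbf 1_{\{v=r\}}$ gives
$$\mathbb E\int_Kg^2\mathbf 1_{\{v=r\}}=\lim_{h\to0}\mathbb E\int_KY_h^2\,\mathbf 1_{\{v(t,x)=r,\ v(t,x+h)\ne r\}}.$$
By continuity of translations in $L^1$, the measure of the set in the last indicator tends to zero. The Cauchy–Schwarz inequality shows that the limit is zero. ∎

Suppose now that $\sigma$ is lower semicontinuous. The functions $\sigma_n$ of Theorem 1 are $n$-Lipschitz, and $0\le\sigma_n\uparrow\sigma$. Thus, whenever $r_n\to r$,
$$\liminf_n\sigma_n(r_n)\ge\sigma(r),\qquad\text{and}\qquad\sigma_n(r_n)\to\sigma(r)\ \text{ if }r\notin D.\tag{15}$$

**Proposition 9.** *Assume (H) and (M), with $\sigma$ lower semicontinuous. Let $(w_n,\,b(t,x,w_n),\,\sigma_n(w_n)+d_n)$ be Itô fields with $w_n(0)=u_0\in C_{\rm tem}$. Suppose that the $d_n$ are tempered uniformly in $n$, and that $\mathbb E\int_Kd_n^2\to0$ for every compact $K$. Then $(w_n)$ is tight in $C([0,\infty);C_{\rm tem})$, and every limit law is the law of a solution of (1).*

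*Proof.* By (4) and Gronwall's lemma, the $w_n$ are tempered uniformly in $n$. Put $\tilde w_n(t)=w_n(t)-G_t*u_0$. The standard heat kernel increment bounds give, for all $q\ge2$ and $c>0$,
$$\|\tilde w_n(t,x)-\tilde w_n(t',x')\|_{L^q(\Omega)}\le Ce^{c|x|}\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)$$
when $t,t'\le T$ and $|x-x'|\le1$. Tightness follows from Kolmogorov's criterion, as in [S, Section 6].

The continuous fields $S_n(t,x)=\int_0^t\int_0^x\sigma_n(w_n)^2\,dy\,ds$ are tight by the same criterion. Along a subsequence, Skorokhod's theorem lets us assume that $(w_n,S_n)\to(w,S)$ almost surely.

Pathwise, the functions $\sigma_n(w_n)^2$ are locally uniformly bounded. So they converge locally weak-\* to $\alpha=\partial_t\partial_xS$. Backward difference quotients give a version of $\alpha$ that is predictable for the filtration of $(w,S)$. By (15) and (H), almost everywhere,
$$\sigma(w)^2\le\alpha\le A^2(1+|w|)^2,\qquad\alpha=\sigma(w)^2\ \text{ on }\{w\notin D\}.\tag{16}$$

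The moment bounds allow passage to the limit in the martingale identities. Thus, for $\phi\in C_c^\infty$,
$$\mathsf M_t(\phi)=\langle w(t)-u_0,\phi\rangle-\int_0^t\big(\tfrac12\langle w,\phi''\rangle+\langle b(s,\cdot,w),\phi\rangle\big)ds$$
is a continuous martingale with bracket $\int_0^t\langle\alpha,\phi^2\rangle ds$. It extends to an orthogonal martingale measure [W].

Take an independent white noise $W'$. By Lévy's characterization,
$$W=\alpha^{-1/2}\mathbf 1_{\{\alpha>0\}}\mathsf M+\mathbf 1_{\{\alpha=0\}}W'$$
is a white noise, and $\mathsf M=\sqrt\alpha\,W$. Passing to the mild form shows that $(w,b(t,x,w),\sqrt\alpha)$ is an Itô field.

Since $D$ is countable, Lemma 8 gives $\alpha=0$ almost everywhere on $\{w\in D\}$. By (16), $\sigma(w)=0$ there too. So $\sqrt\alpha=\sigma(w)$ almost everywhere, and $w$ solves (1). ∎

## 6. Proof of Theorem 1

The lower semicontinuous envelope $\sigma_*$ of $\sigma$ satisfies (H) and (M), with the same rising and falling open intervals. We have $0\le\sigma_*\le\sigma$, with equality off $D$. By Lemma 8, every solution $u$ satisfies $\sigma(u)=\sigma_*(u)$ almost everywhere. We may therefore assume that $\sigma$ is lower semicontinuous.

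**(a)** Mollify and cut off $b$ to obtain $b_m\in C_c^\infty(\mathbb R^3)$ that satisfy (H) with a common constant $A_1$, and such that $b_m(t,x,r)\to b(t,x,r)$ for almost every $(t,x)$ and all $r$. The convergence follows from Lebesgue's differentiation theorem at rational $r$ and the Lipschitz bound.

Let $u$ be any solution of (1), and put $d_n=\sigma(u)-\sigma_n(u)$. Then $0\le d_n\le\sigma(u)$ and $d_n\to0$ pointwise. Fix $m$. On the probability space of $u$, and with the same noise, solve the Lipschitz equation
$$w_n=\mathcal M_G\big[u_0,\ b_m(t,x,w_n),\ \sigma_n(w_n)+d_n\big].$$
By Propositions 9 and 7, the law of $w_n$ converges to the unique solution law $\mathbf P_m$ for the coefficients $(b_m,\sigma)$ and initial value $u_0$. This law does not depend on the choice of $u$.

The difference $v=u-w_n$ is an Itô field with $v(0)=0$. Its noise coefficient is $\sigma_n(u)-\sigma_n(w_n)=c_2v$, with $|c_2|\le n$. Its drift is $c_1v+(b-b_m)(t,x,u)$, with $|c_1|\le A_1$. Lemma 3, applied to $v$ and $-v$, gives
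$$\sup_{t\le T}\int e^{-|x|}\,\mathbb E|u-w_n|(t,x)\,dx\le e^{(1+A_1)T}\,\mathbb E\int_0^T\!\!\int e^{-|x|}\,|b-b_m|(t,x,u)\,dx\,dt=:\epsilon_m.$$
The right-hand side does not depend on $n$, and $\epsilon_m\to0$ by dominated convergence.

Let $\Psi$ be a bounded Lipschitz function of finitely many variables $\langle u(t_k),\phi_k\rangle$, with $t_k\le T$ and $\phi_k\in C_c(\mathbb R)$. Letting $n\to\infty$ gives
$$\Big|\mathbb E\Psi(u)-\int\Psi\,d\mathbf P_m\Big|\le C_\Psi\,\epsilon_m.$$
Hence $\mathbb E\Psi(u)=\lim_m\int\Psi\,d\mathbf P_m$ is the same for every solution. Such functionals determine the law.

**(b)** Let $w_n$ solve (1) with the Lipschitz coefficients $(b,\sigma_n)$. Proposition 9 with $d_n=0$ gives existence. By (a), the whole sequence converges in law.

**(c)** Take $w_n$ as in (b). Since $\sigma_n(r_0)=0$, Lemma 3 applies to $v=r_0-w_n$ with $f=-b(t,x,r_0)\le0$. So $w_n\ge r_0$. By (a) and (b), every solution satisfies $u\ge r_0$. The reversed statement follows in the same way with $v=w_n-r_0$. ∎

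## References

[A1] *Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient*, arXiv:2611.26544.

[A2] *Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion*, arXiv:2612.17220.

[BMP] K. Burdzy, C. Mueller, E. Perkins, *Nonuniqueness for nonnegative solutions of parabolic stochastic partial differential equations*, Illinois J. Math. 54 (2010); arXiv:1008.2126.

[CFG] J. T. Cox, K. Fleischmann, A. Greven, *Comparison of interacting diffusions and an application to their ergodic theory*, Probab. Theory Related Fields 105 (1996), 513–528.

[DD] G. Da Prato, A. Debussche, *Ergodicity for the 3D stochastic Navier–Stokes equations*, J. Math. Pures Appl. 82 (2003), 877–947.

[DO] A. Debussche, C. Odasso, *Markov solutions for the 3D stochastic Navier–Stokes equations with state dependent noise*, J. Evol. Equ. 6 (2006), 305–324.

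[H1] Y. Han, *Stochastic heat equation with nondegenerate Hölder diffusion coefficient: uniqueness below the three-fourth threshold*, arXiv:2608.01279.

[H2] Y. Han, *Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full Hölder regime*, arXiv:2611.07310.

[JKM] M. Joseph, D. Khoshnevisan, C. Mueller, *Strong invariance and noise-comparison principles for some parabolic stochastic PDEs*, Ann. Probab. 45 (2017), 377–403.

[KT] J. Koskela, O. Tough, *Well-posedness for Wright–Fisher SPDEs with measurable drift*, arXiv:2609.23518.

[Ku] H. Kunita, *Stochastic Flows and Stochastic Differential Equations*, Cambridge University Press, 1990.

[LXY] P.-S. Li, J. Xiong, X. Yang, *Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise*, arXiv:2612.06210.

[MMP] C. Mueller, L. Mytnik, E. Perkins, *Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-Hölder diffusion coefficients*, Ann. Probab. 42 (2014), 2032–2112.

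[MP] L. Mytnik, E. Perkins, *Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case*, Probab. Theory Related Fields 149 (2011), 1–96.

[My] L. Mytnik, *Weak uniqueness for the heat equation with noise*, Ann. Probab. 26 (1998), 968–984.

[S] T. Shiga, *Two contrasting properties of solutions for one-dimensional stochastic partial differential equations*, Canad. J. Math. 46 (1994), 415–437.

[W] J. B. Walsh, *An introduction to stochastic partial differential equations*, Lecture Notes in Math. 1180, Springer, 1986.
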